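\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\SL}{{\rm SL}_2(\R)}
\newcommand{\ca}{c_{\rm area}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\fd}{{\rm fd}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\eps}{\varepsilon}
\newcommand{\std}{\stackrel{d}{\longrightarrow}}

\begin{document}
\title[Cauchy limit laws for quasimorphisms]{Cauchy limit laws for quasimorphisms of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Cauchy limit law for every homogeneous quasimorphism of a pure mapping class group, when the pseudo-Anosov conjugacy classes are ordered by dilatation. The scale is given by the values on Dehn twists and by area Siegel--Veech constants. This carries the theorem of Sarnak and Mozzochi on linking numbers of modular knots from the torus to all surfaces of higher complexity. The proof rests on a limit theorem for the twisting of Teichm\"uller geodesics, obtained from Stokes' formula on Teichm\"uller discs. We apply it to arbitrary translation surfaces, to the Masur--Veech measure, to closed geodesics, and to linking numbers and signatures of pure braids.
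\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the distribution of quasimorphisms on the pseudo-Anosov elements of a mapping class group. A function $\varphi$ on a group $\Gamma$ is a {\em homogeneous quasimorphism} if, for some $D<\infty$,
\[
|\varphi(\gamma\gamma')-\varphi(\gamma)-\varphi(\gamma')|\le D
\quad\mbox{and}\quad \varphi(\gamma^k)=k\,\varphi(\gamma)\,,\qquad \gamma,\gamma'\in\Gamma,\ k\in\Z\,.
\]
Such a function is constant on conjugacy classes and additive on commuting elements; see Calegari \cite{scl}.

The basic example is the homogeneous Rademacher function $\Psi$ on ${\rm PSL}_2(\Z)$. Ghys \cite{ghys} showed that it gives the linking number of a modular knot with the trefoil. Its distribution was found by Sarnak \cite{sarnak} and Mozzochi \cite{mozzochi}. Throughout, $Z$ denotes a standard Cauchy variable.

\begin{theorem}\label{thm:sarnak}
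For hyperbolic $\gamma\in{\rm PSL}_2(\Z)$, let $\ell(\gamma)$ be the logarithm of its spectral radius. Choose $\gamma_R$ uniformly among the primitive hyperbolic conjugacy classes with $\ell\le R$. Then
\[
\frac{\Psi(\gamma_R)}{\ell(\gamma_R)}\std\frac6\pi\,Z\,,\qquad R\to\infty\,.
\]
\end{theorem}

The Cauchy law comes from rare deep excursions into the cusp. It also appears in Vardi's theorem on Dedekind sums \cite{vardi}, and in the work of Guivarc'h and Le Jan \cite{glj} and Enriquez and Le Jan \cite{elj} on windings of geodesics on hyperbolic surfaces. Burrin and von Essen \cite{bve} extended Theorem~\ref{thm:sarnak} to Rademacher symbols of several families of Fuchsian groups. When the sampling does not see a cusp, quasimorphisms have Gaussian limits; see Calegari and Fujiwara \cite{cf} for word metrics, Bj\"orklund and Hartnick \cite{bh} for random walks, and Carrasco and Rodriguez Hertz \cite{crh} for closed hyperbolic manifolds.

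Up to its center, the mapping class group of the torus is ${\rm PSL}_2(\Z)$, and $e^{\ell}$ is the dilatation. The problem we address is whether Theorem~\ref{thm:sarnak} has a counterpart for other surfaces. Eskin and Mirzakhani \cite{em} and Eskin, Mirzakhani and Rafi \cite{emr} counted pseudo-Anosov classes by dilatation. Gadre, Maher and Tiozzo \cite{gmt} related the twisting of a Teichm\"uller geodesic to its excursions into horoballs. Gadre \cite{gadre1,gadre2} proved a strong law for trimmed sums of unsigned twists, with the area Siegel--Veech constant in the limit. Arana-Herrera and Honaryar \cite{ahh} obtained Gaussian limits for the action of mapping classes on homology. To our knowledge, no analog of Theorem~\ref{thm:sarnak} has been proved for a Teichm\"uller space of complex dimension greater than one. The proofs in \cite{sarnak,mozzochi,bve} use the Selberg trace formula, which is not available there.

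We solve this problem for all homogeneous quasimorphisms at once. Let $\Gamma$ have finite index in the pure mapping class group, and let $\gamma_R$ be a uniformly chosen closed Teichm\"uller geodesic of length $\ell(\gamma_R)\le R$. We will show that
\begin{equation}\label{eq:goal}
\frac{\varphi(\gamma_R)}{\ell(\gamma_R)}\std\Big(2\pi\sum_\tau\ca(\tau)\,|\varphi(\tau)|\Big)\,Z\,.
\end{equation}
Here $\tau$ runs through the finitely many $\Gamma$-orbits of simple closed curves, $\varphi(\tau)$ is the value of $\varphi$ per Dehn twist about a curve in $\tau$, and $\ca(\tau)>0$ is the area Siegel--Veech constant of the cylinders of this type.

The main tool is a differential identity. On a Teichm\"uller disc, the twist and the modulus of a flat cylinder are conjugate harmonic functions. Let $W$ be a weighted sum of twists and $F\ge0$ the corresponding sum of moduli. For $Y=e^{-\eps F+i\eps W}$, the mean $\langle\cdot\rangle_r$ over the hyperbolic circle of radius $r$ satisfies
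\begin{equation}\label{eq:key}
\sinh r\;\frac{d}{dr}\langle Y\rangle_r=\int_0^r\big\langle Y\,(-\eps\,\Delta F+\eps^2\,\mathcal E)\big\rangle_s\,\sinh s\,ds\,.
\end{equation}
The function $\Delta F$ is bounded, although $F$ has infinite mean. Moreover, the square of the largest modulus does not occur in $\mathcal E$. Thus the ergodic theorem turns \eqref{eq:key} into the differential equation of the Cauchy characteristic function, and no rate of mixing is needed. Damping a characteristic function by a conjugate harmonic function is a classical device. It underlies Boole's identity and the results of Aizenman and Warzel \cite{aw} on Herglotz functions.

The plan is as follows. Section~\ref{sec:prel} introduces twisting sums and two conditions on the initial distribution. In Section~\ref{sec:main} we prove a general Cauchy limit theorem for these sums, Theorem~\ref{thm:main}. Section~\ref{sec:exam} contains the applications. Theorem~\ref{thm:every} treats a random direction on an arbitrary translation surface. Theorems~\ref{thm:flow} and~\ref{thm:closed} are our main results on mapping class groups, and the second one contains \eqref{eq:goal}. For pure braids all constants are explicit. In particular, by Theorem~\ref{thm:braid}, the linking number of two strands minus the fractional Dehn twist coefficient has Cauchy scale $1/\pi$, whatever the number of strands.

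\section{Preliminaries}\label{sec:prel}
\subsection{Cylinders and twisting}
Let $S$ be an oriented surface of genus $g$ with $p$ punctures, where $\kappa=3g-3+p\ge2$. We write $\cT$ for its Teichm\"uller space, $d_\cT$ for the Teichm\"uller distance, and $\cQ$ for the bundle of quadratic differentials of area one over $\cT$. The group $\SL$ acts on $\cQ$. It contains the rotations $r_\theta$ and the Teichm\"uller flow $g_t={\rm diag}(e^t,e^{-t})$.

Let $\Gamma$ be a subgroup of finite index in the mapping class group. The kernel of its action on $\cT$ is finite and central, and homogeneous quasimorphisms descend to the quotient. We always divide by this kernel. A {\em curve} is an isotopy class of essential non-peripheral simple closed curves, and a {\em type} is a $\Gamma$-orbit of curves. There are finitely many types. A {\em weight} is a real function $c\mapsto w_c$ on curves which has a constant value $w_\tau$ on each type $\tau$. The letter $C$ stands for positive constants which may change from line to line.

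A {\em cylinder} of $q\in\cQ$ is a maximal open flat cylinder containing no zero or puncture. We identify it with its core curve $c$. Its modulus $y_c$ is its height divided by its circumference. Only finitely many moduli exceed a given positive number. We write $y^{(1)}\ge y^{(2)}$ for the two largest moduli.

If two distinct cylinders meet, a closed geodesic of each crosses the other from side to side. Hence
\begin{equation}\label{eq:cross}
y_c\,y_{c'}\le1\quad\mbox{if the cylinders $c\ne c'$ meet.}
\end{equation}
So the cylinders of modulus greater than $1$ are disjoint, and there are at most $\kappa$ of them.

Let $\pm v\in\mathbb C$ be the holonomy of the core of $c$. For $A\in\SL$, acting $\R$-linearly on $\mathbb C$, put
\[
z_c(A)=x_c(A)+i\,y_c(A)=\frac{A(i\,y_c\,v)}{A(v)}\,.
\]
Then $y_c(A)$ is the modulus of $c$ on $Aq$, and $x_c(A)$ is the number of turns by which $A$ shears one boundary circle against the other. Replacing $q$ by another point of its orbit changes $x_c$ only by an additive constant.

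Each $z_c$ is a bijection from the {\em Teichm\"uller disc} ${\rm SO}(2)\backslash\SL$ of $q$ onto the upper half-plane. Two of these maps differ by a real M\"obius transformation. We give the disc the orientation and the metric of curvature $-1$ for which all $z_c$ are orientation preserving isometries. The paths $t\mapsto g_tr_\theta$, $\theta\in[0,\pi)$, are the geodesic rays from the center, traversed with speed $2$. If the core of $c$ makes the angle $\psi$ with the vertical on $r_\theta q$, then
\begin{equation}\label{eq:mod}
y_c(g_tr_\theta)=\frac{y_c}{e^{2t}\sin^2\psi+e^{-2t}\cos^2\psi}\,.
\end{equation}

Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For a weight $w$, the {\em twisting sum} is
\[
W_T(q)=\sum_c w_c\int_0^T\chi(y_c(g_t))\,dx_c(g_t)\,.
\]
It counts, with signs and weights, the twists made up to time $T$ in cylinders of large modulus. It is $\Gamma$-invariant and satisfies $W_{s+t}=W_s+W_t\circ g_s$.

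\subsection{Equidistribution condition}
Let $\mu$ be an $\SL$-invariant probability measure on a stratum of $\cQ/\Gamma$. Consider the pairs (holonomy, area) of the cylinders of type $\tau$. Their mean counting measure on $(\R^2\setminus\{0\})/\pm\,\times\,(0,1]$ is $\SL$-invariant. It is locally finite by invariance and \eqref{eq:cross}. Hence there is a measure $\varrho_\tau$ on $(0,1]$ such that the mean number of these cylinders with circumference at most $L$ and area in $J$ equals $\pi L^2\varrho_\tau(J)$. This is the Siegel--Veech formula; cf.\ \cite{emas}. The {\em area Siegel--Veech constant} is $\ca(\tau)=\int a\,\varrho_\tau(da)$. A cylinder of area $a$ has modulus greater than $t$ exactly when its circumference is less than $\sqrt{a/t}$. Therefore
\begin{equation}\label{eq:sv}
\int\#\{c\in\tau:\ y_c>t\}\,d\mu=\frac{\pi\,\ca(\tau)}{t}\,,\qquad t>0\,.
\end{equation}
The case $t=1$ shows that $\ca(\tau)<\infty$.

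Now let $q$ be a random point of the stratum, with a rotation invariant law $\P$.

\smallskip\noindent
{\em Condition} {\bf ED}: The measures $T^{-1}\int_0^T(g_t)_*\P\,dt$ converge weakly to an $\SL$-invariant probability measure $\mu$ on the stratum which is ergodic for $(g_t)$. Moreover, the random variables $y^{(1)}(g_tq)$, $t\ge0$, are tight.

\subsection{Anti-clustering condition}
If the weight takes both signs, twists in simultaneously degenerating cylinders may cancel. The next condition makes such events negligible.

\smallskip\noindent
{\em Condition} {\bf AC}:
\[
\lim_{T\to\infty}\frac1{T^2}\int_0^T\E\big[\min(y^{(1)}(g_tq),T)\,\min(y^{(2)}(g_tq),T)\big]\,dt=0\,.
\]

\section{Main result}\label{sec:main}
We now state and prove the limit theorem for twisting sums.

\begin{theorem}\label{thm:main}
Let $\P$ be a rotation invariant probability measure on a stratum of $\cQ/\Gamma$, and let $w$ be a weight. Suppose that
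\begin{enumerate}
\item condition {\bf ED} holds with limit $\mu$;
\item either $w\ge0$ or condition {\bf AC} holds.
\end{enumerate}
Then, with the Siegel--Veech constants of $\mu$,
\[
\frac{W_T}{T}\std\Big(2\pi\sum_\tau\ca(\tau)\,|w_\tau|\Big)\,Z\,,\qquad T\to\infty\,.
\]
\end{theorem}

\begin{remark}
Under {\bf AC} the theorem applies to all weights. By the Cram\'er--Wold device, the normalized twisting sums of the different types then converge jointly to independent Cauchy variables. The limit does not depend on $\chi$.
\end{remark}

\begin{proof}
Put $H(y)=\int_0^y\chi$ and
\[
f_\pm=\sum_{\pm w_c>0}|w_c|\,H(y_c)\,,\qquad F=f_++f_-\,.
\]
These functions are smooth on each Teichm\"uller disc, and at most $\kappa$ terms are non-zero at any point. The hyperbolic Laplacian of $H(y)$ is $y^2\chi'(y)$, and $y\chi(y)\le H(y)+2$. Hence
\begin{equation}\label{eq:bounds}
|\Delta f_\pm|\le C\,,\qquad \sum_{\pm w_c>0}|w_c|\,y_c\,\chi(y_c)\le C+f_\pm\,.
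\end{equation}
The cylinder of largest modulus contributes to at most one of $f_+,f_-$, so
\begin{equation}\label{eq:maxmin}
\max(f_+,f_-)\le C\,y^{(1)}\,,\qquad\min(f_+,f_-)\le C\,y^{(2)}\,.
\end{equation}
Within a stratum, cylinders persist under small deformations and have continuous moduli. Also, a limit of cylinders of modulus greater than $1$ is a cylinder. Thus $\Delta F$ is a bounded continuous function on the stratum. By \eqref{eq:sv},
\[
b:=\int\Delta F\,d\mu=\sum_\tau|w_\tau|\int_0^\infty y^2\chi'(y)\,\frac{\pi\,\ca(\tau)}{y^2}\,dy=\pi\sum_\tau\ca(\tau)\,|w_\tau|\,.
\]

Fix $\lambda>0$, and let constants depend on it. Put $\eps=\lambda/T$ and
\[
Y_t=\exp\big(-\eps F(g_tq)+i\eps W_t(q)\big)\,,\qquad M(t)=\E Y_t\,.
\]
By tightness, $\eps F(g_Tq)\to0$ in probability. It therefore suffices to prove that $M(T)\to e^{-2b\lambda}$. Negative $\lambda$ are then covered by conjugating the characteristic function.

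\smallskip\noindent
{\em Proof of the identity \eqref{eq:key}.} Fix $q$, and use polar coordinates $(r,\vartheta)$ on its Teichm\"uller disc. Let $W$ be the integral of the form $\sum_cw_c\chi(y_c)\,dx_c$ along the geodesic from the center. This is a smooth function on the disc. Put $Y=e^{-\eps F+i\eps W}$ and
\[
\alpha_\pm=\sum_{\pm w_c>0}|w_c|\,\chi(y_c)\,(dy_c\mp i\,dx_c)\,,\qquad
\alpha_0=dW-\sum_cw_c\,\chi(y_c)\,dx_c\,.
\]
The Hodge star satisfies $*dx_c=dy_c$ and $*dy_c=-dx_c$. Writing $\vol$ for the area form, we get
\[
*\alpha_\pm=\mp i\,\alpha_\pm\,,\qquad d\alpha_\pm=\pm i\,\Delta f_\pm\,\vol\,,\qquad d\alpha_0=\Delta(f_+-f_-)\,\vol\,.
\]
By \eqref{eq:bounds}, $|\alpha_\pm|\le C(1+f_\pm)$. The form $\alpha_0$ vanishes on radial vectors, so $\alpha_0=a(r,\vartheta)\,d\vartheta$. Here $a(0,\vartheta)=0$ and $|\partial_ra|\le C\sinh r$. It follows that $|\alpha_0|=|a|/\sinh r\le C$.

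Differentiation gives
\[
dY=-\eps\,Y\,(\alpha_++\alpha_--i\alpha_0)\,,\qquad *dY=i\eps\,Y\,(\alpha_+-\alpha_-+*\alpha_0)\,.
\]
The form $*\alpha_0$ is a multiple of $dr$, so it vanishes along circles about the center. Let $B_r$ be the ball of radius $r$. By Stokes' formula,
\begin{align*}
2\pi\sinh r\;\frac d{dr}\langle Y\rangle_r&=\int_{\partial B_r}*dY=i\eps\int_{B_r}d\big(Y(\alpha_+-\alpha_-)\big)\\
&=\int_{B_r}Y\,(-\eps\,\Delta F+\eps^2\,\mathcal E)\,\vol\,,
\end{align*}
where $\mathcal E\,\vol=-i\,(\alpha_++\alpha_--i\alpha_0)\wedge(\alpha_+-\alpha_-)$. This is \eqref{eq:key}. Since $\alpha_\pm\wedge\alpha_\pm=0$,
\begin{equation}\label{eq:err}
|\mathcal E|\le C\,(1+F+f_+f_-)\,.
\end{equation}

Divide \eqref{eq:key} by $\sinh r$ and integrate:
\[
\langle Y\rangle_r-\langle Y\rangle_0=\int_0^rG(r,s)\,\big\langle Y(-\eps\Delta F+\eps^2\mathcal E)\big\rangle_s\,ds\,,\qquad G(r,s)=\sinh s\int_s^r\frac{du}{\sinh u}\,.
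\]
We have $0\le G\le1$, because $\int_s^\infty du/\sinh u={\rm arsinh}(1/\sinh s)$. Also $\int_0^rG(r,s)\,ds=2\log\cosh(r/2)\ge r-2\log2$. Since $|Y|\le1$, replacing $G$ by $1$ in the term with $\Delta F$ costs $O(\eps)$. Now take $r=2t$ and average over $q$. By rotation invariance,
\begin{equation}\label{eq:dec}
M(t)=M(0)-2\eps\,I_1(t)+O(I_2)+O(\eps)\,,\qquad0\le t\le T\,,
\end{equation}
where
\[
I_1(t)=\int_0^t\E\big[Y_s\,\Delta F(g_sq)\big]\,ds\,,\qquad
I_2=\eps^2\int_0^T\E\big[\big((1+F+f_+f_-)\,e^{-\eps F}\big)(g_sq)\big]\,ds\,.
\]
By dominated convergence, $M(0)\to1$.

\smallskip\noindent
{\em Bounds for $I_2$.} We use $xe^{-\eps x}\le\min(x,1/\eps)$. The contribution of $1+F$ is at most
\[
\lambda\eps+\lambda\sup_s\E\min(\eps F(g_sq),1)\,,
\]
which tends to $0$ by tightness. The product $f_+f_-$ vanishes if $w\ge0$. In general, \eqref{eq:maxmin} gives
\[
f_+f_-\,e^{-\eps F}\le C\min(y^{(1)},T)\min(y^{(2)},T)\,,
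\]
and {\bf AC} applies. In both cases $I_2\to0$.

\smallskip\noindent
{\em Bounds for $I_1$.} Fix $L>0$. The derivatives of $F(g_tq)$ and $W_t(q)$ are bounded by $Cy^{(1)}(g_tq)$. In time $L$, moduli change by a factor of at most $e^{2L}$. Hence
\[
|Y_{s+u}-Y_s|\le\min\big(2,\,C\eps Le^{2L}y^{(1)}(g_sq)\big)\,,\qquad0\le u\le L\,.
\]
By tightness, the expectation of the right-hand side tends to $0$ uniformly in $s$. A shift of the variable of integration by $u$ changes $I_1(t)$ by $O(L)$. Averaging over $u\in[0,L]$, we obtain, uniformly for $t\le T$,
\[
I_1(t)=\int_0^t\E\big[Y_s\,A_L(g_sq)\big]\,ds+o(T)\,,\qquad A_L=\frac1L\int_0^L\Delta F\circ g_u\,du\,.
\]
The function $A_L$ is bounded and continuous. So {\bf ED} yields
\[
\limsup_{T\to\infty}\frac1T\sup_{t\le T}\Big|I_1(t)-b\int_0^tM(s)\,ds\Big|\le\int|A_L-b|\,d\mu\,.
\]
By the ergodic theorem, the right-hand side tends to $0$ as $L\to\infty$.

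Thus \eqref{eq:dec} becomes $M(t)=1-2b\eps\int_0^tM(s)\,ds+o(1)$, uniformly for $t\le T$. Since $\eps T=\lambda$, Gronwall's inequality gives $M(T)\to e^{-2b\lambda}$.
\end{proof}

\section{Examples}\label{sec:exam}
We first check the conditions of Theorem~\ref{thm:main} for two initial distributions. We then pass from twisting sums to quasimorphisms, and from geodesic rays to closed geodesics.

\subsection{Translation surfaces}
Here the only randomness is the choice of a direction.

\begin{theorem}\label{thm:every}
Let $\omega$ be any translation surface of area one and genus $g\ge2$, and let $\ca$ be the area Siegel--Veech constant of its orbit closure. If $w\equiv1$ and $\theta$ is uniform on $[0,2\pi)$, then
\[
T^{-1}\,W_T(r_\theta\,\omega^2)\std2\pi\,\ca\,Z\,.
\]
\end{theorem}

\begin{proof}
Let $\P$ be the law of $r_\theta\omega^2$. By Eskin, Mirzakhani and Mohammadi \cite[Theorem 2.6]{emm}, the time averages of $(g_t)_*\P$ converge to the affine probability measure on the orbit closure. This measure is ergodic for $\SL$, and hence for $(g_t)$ by Moore's theorem. Let ${\rm sys}$ denote the length of the shortest saddle connection. Eskin and Masur \cite[Theorem 5.2]{emas} showed that $\sup_{t\ge0}\E[{\rm sys}(g_tq)^{-1}]<\infty$. Since $y^{(1)}\le{\rm sys}^{-2}$, condition {\bf ED} holds.
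\end{proof}

\subsection{The Masur--Veech measure}
From now on $\mu$ is the Masur--Veech probability measure on $\cQ/\Gamma$, and $\ca(\tau)$ refers to $\mu$. This measure is carried by the principal stratum. Every curve is the core of a cylinder on a non-empty open subset of $\cQ$, so $\ca(\tau)>0$ for all $\tau$.

The flow $(g_t)$ is ergodic by Masur \cite{masur} and Veech \cite{veech}. Their Hopf argument shows that invariant functions are locally constant almost everywhere. It applies to every $\Gamma$ of finite index, since the principal stratum of $\cQ$ is connected. By the Howe--Moore theorem, $(g_t)$ and both horocycle flows are mixing.

\begin{proposition}\label{pr:mv}
Conditions {\bf ED} and {\bf AC} hold for $\P=\mu$.
\end{proposition}

\begin{proof}
Condition {\bf ED} follows from invariance and ergodicity.

We claim that almost no $q$ has two parallel cylinders. Fix curves $c\ne c'$. On the open part of the principal stratum where both are cores of cylinders, parallelism is a real analytic equation. So it suffices to show that its solution set has no interior point. Suppose that it has one. After a rotation, both cylinders are vertical there. The curves $c,c'$ are disjoint and have intersection number zero with the vertical foliation $\xi$. In Dehn--Thurston coordinates for a pants decomposition containing $c$ and $c'$, we find $\xi'$ arbitrarily close to $\xi$ with $i(\xi',c)=0<i(\xi',c')$. A differential depends homeomorphically on its pair of foliations \cite{gm}. Replacing $\xi$ by $\xi'$ and normalizing the area, we get nearby differentials on which $c$ is vertical and $c'$ is not. This contradiction proves the claim.

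Let $t>1$ and $e^{2s}=t$. By invariance,
\[
\mu(y^{(2)}>t)=\int\frac1\pi\,\big|\{\theta\in[0,\pi):\ y^{(2)}(g_sr_\theta q)>t\}\big|\,\mu(dq)\,.
\]
By \eqref{eq:mod}, the inequality $y_c(g_sr_\theta)>t$ implies $y_c>1$ and $|\sin\psi|<\sqrt{y_c}/t$. So the integrand is at most $C\sqrt{y^{(1)}}/t$, and $\sqrt{y^{(1)}}$ is integrable by \eqref{eq:sv}. If $q$ has no parallel cylinders, the integrand vanishes for large $t$. Dominated convergence gives $\mu(y^{(2)}>t)=o(1/t)$. By \eqref{eq:sv}, we also have $\mu(y^{(1)}>t)=O(1/t)$. Therefore
\[
\int\min(y^{(1)},T)^2\,d\mu=O(T)\,,\qquad\int\min(y^{(2)},T)^2\,d\mu=o(T)\,,
\]
and {\bf AC} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Quasimorphisms along geodesic rays}
Let $\varphi$ be a homogeneous quasimorphism on $\Gamma$. Choose $k_0\ge1$ such that $T_c^{k_0}\in\Gamma$ for every Dehn twist $T_c$. Put
\[
\varphi(\tau)=\frac{\varphi(T_c^{k_0})}{k_0}\quad(c\in\tau)\,,\qquad\sigma(\varphi)=2\pi\sum_\tau\ca(\tau)\,|\varphi(\tau)|\,.
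\]
The group $\Gamma$ acts freely on an open subset of $\cQ$ of full measure. A measurable fundamental domain amounts to a measurable map $m:\cQ\to\Gamma$ with $m(\gamma q)=\gamma\,m(q)$ almost everywhere. The mapping class traced out by the geodesic up to time $T$ is $m(q)^{-1}m(g_Tq)$. We set
\[
\varphi_T(q)=\varphi\big(m(q)^{-1}m(g_Tq)\big)\,,
\]
which is a function on $\cQ/\Gamma$.

\begin{theorem}\label{thm:flow}
For every fundamental domain, $\varphi_T/T\std\sigma(\varphi)Z$ under $\mu$. Moreover, for bounded measurable $a_1,a_2$ on $\cQ/\Gamma$ and bounded Lipschitz $\phi$ on $\R$,
\begin{equation}\label{eq:mix}
\int a_1\cdot(a_2\circ g_T)\cdot\phi(\varphi_T/T)\,d\mu\to\int a_1\,d\mu\,\int a_2\,d\mu\;\E\,\phi(\sigma(\varphi)Z)\,.
\end{equation}
\end{theorem}

\begin{remark}
The scale $\sigma(\varphi)$ is zero exactly when all $\varphi(\tau)$ vanish. The theorem then says that $\varphi_T/T\to0$ in probability. On closed surfaces, quasimorphisms with $\sigma(\varphi)>0$ exist by Endo and Kotschick \cite{ek} and Bavard duality \cite{scl}. Statements of the form \eqref{eq:mix} are known as mixing limit theorems; see Arana-Herrera and Forni \cite{ahf} for a general treatment.
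\end{remark}

\begin{proof}
By invariance of $\mu$, a change of fundamental domain changes $\varphi_T$ by a tight family of random variables. So we are free to choose $m$.

Given $q$, shrink the height of every cylinder of modulus greater than $e^2$ linearly, until its modulus is $e^2$. Leave its boundary and the rest of the surface unchanged. This gives a marked flat surface $\hat q$, with conformal structure $\hat X(q)\in\cT$. The map $\hat X$ is $\Gamma$-equivariant and invariant under rotations. Fix $X_0\in\cT$, and let $m(q)X_0$ be a point of $\Gamma X_0$ closest to $\hat X(q)$. Over a fundamental domain in $\cT$ we break ties by an enumeration of $\Gamma$, and we extend by equivariance. Then $m$ is invariant under rotations.

Let $W$ be the twisting sum with $w_\tau=\varphi(\tau)$. We choose the handedness of the Dehn twists to match the sign of $x_c$. This choice does not affect $\sigma(\varphi)$.

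\begin{lemma}\label{lem:comp}
We have $\sup_{0\le t\le1}\int|\varphi_t-W_t|\,d\mu<\infty$.
\end{lemma}

\begin{proof}
We use two known estimates. Let ${\rm ext}(X)$ be the smallest extremal length of a curve on $X$. Minsky's product region theorem \cite{minsky96} and the cocompactness of the thick part give
\begin{equation}\label{eq:g1}
d_\cT(X,\Gamma X_0)\le C+C\log^+(1/{\rm ext}(X))\,.
\end{equation}
By the distance formulas of Masur and Minsky \cite{mm} and Rafi \cite{rafi}, the word length of $\gamma\in\Gamma$ is at most $C\exp(C\,d_\cT(X_0,\gamma X_0))$. Hence
\begin{equation}\label{eq:g2}
|\varphi(\gamma)|\le C\exp\big(C\,d_\cT(X_0,\gamma X_0)\big)\,.
\end{equation}

\smallskip\noindent
{\em Removing the twists.} Let $0\le t\le1$ and $q'=g_tq$. Let $\mathcal C$ be the set of cylinders of $q$ with $y_c>1$. They are disjoint, and they include all cylinders which are shrunk on $q$ or on $q'$. Consider the composite map $\hat q\to q\to q'\to\hat q'$. Outside these cylinders its derivative is $g_t$. On $c\in\mathcal C$, rescaled to circumference one on both surfaces, it is
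\[
(u,v)\mapsto\big(u+x_c(g_t)\,v/\hat y,\ \hat y'\,v/\hat y\big)\,,\qquad(u,v)\in\R/\Z\times[0,\hat y]\,,
\]
where the moduli $\hat y,\hat y'$ lie in $[e^{-2},e^2]$.

Let $j_c$ be a multiple of $k_0$ closest to $x_c(g_t)$. Replace $x_c(g_t)$ by $x_c(g_t)-j_c$ in this formula. The boundary values do not change, and the new map has bounded dilatation. It differs from the old one by $j_c$ twists in each $c$. Thus $\gamma_1=\prod_{c\in\mathcal C}T_c^{j_c}\in\Gamma$ satisfies
\[
d_\cT\big(\gamma_1\hat X(q),\hat X(q')\big)\le C\,.
\]
The twists commute, so $\varphi(\gamma_1)=\sum_{c\in\mathcal C}w_cj_c$. If $y_c\ge2e^2$, then $\chi(y_c(g_s))=1$ for $0\le s\le1$. All other cylinders satisfy $|dx_c(g_s)/ds|\le C$ on this interval, and at most $\kappa$ of them contribute to $W$ at any time. Hence $|\varphi(\gamma_1)-W_t(q)|\le C$.

Write $m(q)^{-1}m(q')=\big(m(q)^{-1}\gamma_1m(q)\big)\,\gamma_2$. By the triangle inequality,
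\[
d_\cT(X_0,\gamma_2X_0)=d_\cT\big(\gamma_1m(q)X_0,m(q')X_0\big)\le2\,d_\cT(\hat X(q),\Gamma X_0)+C\,.
\]
Together with \eqref{eq:g1} and \eqref{eq:g2}, this gives
\begin{equation}\label{eq:rem}
|\varphi_t(q)-W_t(q)|\le C\big(1+1/{\rm ext}(\hat X(q))\big)^C\,.
\end{equation}

\smallskip\noindent
{\em Bounds for the extremal length.} Put $s={\rm sys}(q)$. We show that
\begin{equation}\label{eq:ext}
1/{\rm ext}(\hat X(q))\le C\,(1+\log^+(1/s))\,.
\end{equation}
This is a form of Minsky's estimates for flat and expanding annuli \cite{minsky92}; we give a direct argument.

By \eqref{eq:cross}, all cylinders of $\hat q$ have modulus at most $e^2$. A saddle connection of $\hat q$ either comes from $q$ or crosses a shrunk cylinder. In both cases its length is at least $s$. Let $\Sigma$ be the set of zeros and punctures of $\hat q$. Put $\rho=\max(s,{\rm dist}(\cdot,\Sigma))$, and divide the flat metric by $\rho$. The $r$-neighborhood of $\Sigma$ has flat area at most $\min(Cr^2,1)$. So the new metric has area at most $C(1+\log^+(1/s))$. It remains to bound the new lengths of curves from below.

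Consider a loop through a point $z_0$, of new length at most $\delta=10^{-2}$. Since $\rho$ is $1$-Lipschitz, its flat length is at most $2\delta\rho(z_0)$. Put $d_0={\rm dist}(z_0,\Sigma)$. If $d_0\le s/4$, the loop lies in the open $s/2$-neighborhood of $\Sigma$. This is a disjoint union of discs about the points of $\Sigma$, so the loop is trivial or peripheral.

If $d_0>s/4$, let $\iota$ be the isometric immersion of the Euclidean disc of radius $d_0$ with $\iota(0)=z_0$. The loop lifts to a path from $0$ to a point $v$ with $|v|\le8\delta d_0$. Suppose that $v\ne0$. For one choice of sign, $\iota(v\pm z)=\iota(z)$ wherever both sides are defined. The minus sign is impossible, since $\iota$ is locally injective at $v/2$. The plus sign gives a cylinder of circumference at most $|v|$ and height at least $d_0$. Its modulus is at least $1/(8\delta)>e^2$, which is also impossible. Thus $v=0$ and the loop is trivial. This proves \eqref{eq:ext}.

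Finally, $\mu({\rm sys}<s)=O(s^2)$ by Masur and Smillie \cite{ms}. So the right-hand side of \eqref{eq:rem} is integrable.
\end{proof}

\noindent
{\em The limit law.} Put $R_t=\varphi_t-W_t$. Then $|R_{s+t}-R_s-R_t\circ g_s|\le D$. By Lemma~\ref{lem:comp}, $R_t$ is bounded in $L^1(\mu)$ on bounded time intervals. The map $r_{\pi/2}g_L$ preserves $\mu$ and reverses the geodesic segment of length $L$. It changes the sign of $W_L$. It also changes the sign of $\varphi_L$, since $m$ is invariant under rotations. Therefore $\int R_L\,d\mu=0$. Cutting $[0,T]$ into blocks of length $L$ and applying the mean ergodic theorem to $g_L$, we obtain
\[
\limsup_{T\to\infty}\frac1T\int|R_T|\,d\mu\le\frac DL\,.
\]
Since $L$ is arbitrary, $R_T/T\to0$ in $L^1(\mu)$. The first assertion now follows from Theorem~\ref{thm:main} and Proposition~\ref{pr:mv}.

\smallskip\noindent
{\em Proof of \eqref{eq:mix}.} Let $(n_s)$ be the horocycle flow with $g_Tn_s=n_{se^{-2T}}g_T$, and fix $s$. The element $m(n_sq)^{-1}m(q)$ does not depend on $T$. The element $m(g_Tq)^{-1}m(g_Tn_sq)$ has the same law as $m(q)^{-1}m(n_{se^{-2T}}q)$, so it is the identity with probability tending to one. Hence $(\varphi_T\circ n_s-\varphi_T)/T\to0$ in probability. Similarly, $a_2\circ g_T\circ n_s-a_2\circ g_T\to0$ in $L^2(\mu)$.

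Consequently $G_T=(a_2\circ g_T)\,\phi(\varphi_T/T)$ satisfies $\|G_T\circ n_s-G_T\|_2\to0$. Every weak limit point of $G_T-\int G_T\,d\mu$ is invariant under $(n_s)$ and has mean zero. By ergodicity it vanishes. Thus
\[
\int a_1G_T\,d\mu-\int a_1\,d\mu\int G_T\,d\mu\to0\,.
\]
In $\int G_T\,d\mu$ we now take $g_Tq$ as the variable of integration. The same argument, with the opposite horocycle flow, separates $a_2$ from $\phi(\varphi_T/T)$.
\end{proof}

\subsection{Pseudo-Anosov classes}
A {\em closed geodesic} is a periodic orbit of $(g_t)$ on $\cQ/\Gamma$, and its length $\ell$ is the least period. A lift to $\cQ$ is translated by $\ell$ under a pseudo-Anosov element $\gamma\in\Gamma$ with dilatation $e^\ell$. Up to conjugacy, two choices of $\gamma$ have a common power. So $\varphi(\gamma)$ depends only on the closed geodesic.

Let $N_\Gamma(R)$ be the number of closed geodesics with $\ell\le R$, and put $h=2\kappa$. Let $\Gamma_0$ be the pure mapping class group, which fixes each puncture. For a closed surface this is the whole mapping class group. By \cite{em} and \cite[Theorem 1.2]{emr},
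\begin{equation}\label{eq:pgt}
N_{\Gamma_0}(R)\sim\frac{e^{hR}}{hR}\,,\qquad R\to\infty\,.
\end{equation}

\begin{theorem}\label{thm:closed}
Let $\Gamma$ have finite index in $\Gamma_0$, and let $\varphi^1,\dots,\varphi^r$ be homogeneous quasimorphisms on $\Gamma$. Choose $\gamma_R$ uniformly among the closed geodesics of length at most $R$. Then, as $R\to\infty$,
\[
\Big(\frac{\varphi^j(\gamma_R)}{\ell(\gamma_R)}\Big)_{j\le r}\std\Big(2\pi\sum_\tau\ca(\tau)\,\varphi^j(\tau)\,Z_\tau\Big)_{j\le r}\,,
\]
where the $Z_\tau$ are independent standard Cauchy variables. In particular, \eqref{eq:goal} holds.
\end{theorem}

\begin{remark}
The proof follows the flow box method of Margulis \cite{margulis}, which is also used in \cite{em,emr}, with \eqref{eq:mix} in place of ordinary mixing. We need $\Gamma_0$ to be pure only because \eqref{eq:pgt} is stated in \cite{emr} for this group.
\end{remark}

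\begin{proof}
By the Cram\'er--Wold device it suffices to treat a single $\varphi$. Write $\sigma=\sigma(\varphi)$. We also write $\mu$ for the lift of $\mu$ to $\cQ$.

The vertical and horizontal foliations identify $\cQ$ with the set of filling pairs of measured foliations with intersection number one \cite{gm}. Put $\|\xi\|={\rm Ext}_{X_0}(\xi)^{1/2}$, and identify the sphere of projective measured foliations with $\{\|\xi\|=1\}$. For filling $\xi,\eta$ in this sphere and $s\in\R$, let $(\xi,\eta,s)$ denote the differential with foliations $e^s\xi$ and $e^{-s}\eta/i(\xi,\eta)$. The flow translates $s$.

The Masur--Veech measure is induced by the product of two Thurston measures, each invariant and homogeneous of degree $h$; see \cite{masur,abem}. Let $\nu$ be the corresponding cone measure on the sphere. Then
\begin{equation}\label{eq:prod}
d\mu={\rm const}\cdot i(\xi,\eta)^{-h}\,d\nu(\xi)\,d\nu(\eta)\,ds\,,\qquad\nu(\gamma V)=\int_V\|\gamma\xi\|^{-h}\,d\nu(\xi)\,,
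\end{equation}
where $\gamma V$ is the image of a set $V$ under the projective action.

Fix $\eps\in(0,1/2)$. A {\em box} is a set $B=V\times V'\times J$ with the following properties.
\begin{itemize}
\item $V$ and $V'$ are closed topological balls with $\nu$-null boundaries, and every pair in $V\times V'$ fills.
\item $\log i(\xi,\eta)$ varies by at most $\eps$ on $V\times V'$, and $J$ is an interval of length $|J|\le\eps$.
\item $\gamma B\cap B=\emptyset$ for all $\gamma\ne1$ in $\Gamma_0$.
\end{itemize}
Using small cubes in piecewise linear charts, we choose finitely many boxes whose images in $\cQ/\Gamma$ are disjoint and have total measure at least $1-\eps$.

Fix a box, and put $u_t(\gamma)=\mu(B\cap g_{-t}\gamma B)$ for $\gamma\in\Gamma_0$. Call $\gamma$ {\em admissible} if $\gamma V\subset{\rm int}\,V$, $\gamma^{-1}V'\subset{\rm int}\,V'$, and $u_t(\gamma)>0$ for some $t\ge1$.

\begin{lemma}\label{lem:close}
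An admissible $\gamma$ is pseudo-Anosov, and its axis crosses $B$ in a segment of length $|J|$. If $\ell(\gamma)$ is its translation length, then $u_t(\gamma)=0$ for $|t-\ell(\gamma)|>2\eps$, and
\begin{equation}\label{eq:weight}
\int_\R e^{ht}\,u_t(\gamma)\,dt\le e^{4h\eps}\,|J|\,\mu(B)\,.
\end{equation}
The sum of $u_t(\gamma)$ over all other $\gamma\in\Gamma_0$ tends to $0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By Brouwer's theorem, $\gamma$ fixes projective classes $\xi_\gamma\in V$ and $\eta_\gamma\in V'$. It preserves their intersection number. So $\gamma\xi_\gamma=e^\ell\xi_\gamma$ and $\gamma\eta_\gamma=e^{-\ell}\eta_\gamma$ for some real $\ell$. For $\xi_1\in V$, the point $\xi=\gamma\xi_1/\|\gamma\xi_1\|$ lies in $V$, and
\[
\|\gamma\xi_1\|\,i(\xi,\eta_\gamma)=i(\xi_1,\gamma^{-1}\eta_\gamma)=e^\ell\,i(\xi_1,\eta_\gamma)\,.
\]
Hence $|\log\|\gamma\xi_1\|-\ell|\le\eps$.

If $(\xi,\eta,s)\in B\cap g_{-t}\gamma B$, then $\xi$ has the above form, and both $s$ and $s+t-\log\|\gamma\xi_1\|$ lie in $J$. This forces $|t-\ell|\le2\eps$. In particular $\ell>0$, so $\gamma$ is pseudo-Anosov with axis $\{(\xi_\gamma,\eta_\gamma)\}\times\R$. For fixed $\xi$, the possible pairs $(s,t)$ have Lebesgue measure at most $|J|^2$. By \eqref{eq:prod}, $\nu(\gamma V)\le e^{-h(\ell-\eps)}\nu(V)$. The density $i(\xi,\eta)^{-h}$ varies on $B$ by a factor of at most $e^{h\eps}$. These facts give \eqref{eq:weight}.

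Now let $\gamma\in\Gamma_0$ be arbitrary. Suppose that $q=(\xi,\eta,s)$ and $\gamma^{-1}g_tq=(\xi_2,\eta_2,s_2)$ both lie in $B$. Up to factors bounded above and below, $\xi=e^{-t}\gamma\xi_2$ and $\eta=e^t\gamma\eta_2$. So every $\xi_1\in V$ satisfies
\[
i(\gamma\xi_1,\xi)\le Ce^{-t}\,,\qquad C\,\|\gamma\xi_1\|\ge i(\gamma\xi_1,\eta)\ge e^t/C\,,
\]
with $C$ depending on $B$. Put $U_t(\xi)=\{\xi':\|\xi'\|=1,\ i(\xi',\xi)\le Ce^{-2t}\}$. We conclude that $\gamma V\subset U_t(\xi)$. In the same way, $\gamma^{-1}V'\subset U_t(\eta_2)$.

Almost every $\xi$ is arational and uniquely ergodic, and then $i(\xi',\xi)=0$ only for $\xi'=\xi$; see \cite{masur,rees}. For such $\xi$, the compact sets $U_t(\xi)$ decrease to $\{\xi\}$. Let $B(t)$ be the set of $(\xi,\eta,s)\in B$ with $U_t(\xi)\not\subset{\rm int}\,V$ or $U_t(\eta)\not\subset{\rm int}\,V'$. Then $\mu(B(t))\to0$. If $t\ge1$, $u_t(\gamma)>0$ and $\gamma$ is not admissible, then $q$ or $\gamma^{-1}g_tq$ lies in $B(t)$. The box embeds in $\cQ/\Gamma_0$, and the flow preserves the measure. So the sum in question is at most $2\mu(B(t))$.
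\end{proof}

Let $\mathcal A$ be a set of admissible elements with $\liminf_{t\to\infty}\sum_{\gamma\in\mathcal A}u_t(\gamma)\ge a\,\mu(B)^2$. Multiply the sum by $e^{ht}$ and integrate over $[1,R-2\eps]$. By Lemma~\ref{lem:close},
\begin{equation}\label{eq:count}
|J|\cdot\#\{\gamma\in\mathcal A:\ \ell(\gamma)\le R\}\ge\big(a\,e^{-6h\eps}\mu(B)-o(1)\big)\,\frac{e^{hR}}h\,.
\end{equation}
The stabilizer of an orbit through $B$ is cyclic, since the points of $B$ have trivial stabilizers. Put $k=[\Gamma_0:\Gamma]$, so that $N_\Gamma\le kN_{\Gamma_0}$. Proper powers, in $\Gamma$ or in $\Gamma_0$, contribute $O(R^2e^{hR/2})$ to \eqref{eq:count}, and we discard them. Distinct remaining elements have distinct axes. So the left-hand side of \eqref{eq:count} is the total length of a family of disjoint orbit segments in $B$.

\smallskip\noindent
{\em The lower bound.} Let $E\subset\R$ be open. Let $\mathcal A$ consist of the admissible $\gamma\in\Gamma$ with $\varphi(\gamma)/\ell(\gamma)\in E$. Choose a fundamental domain for $\Gamma$ which contains $B$. Then $\varphi_t=\varphi(\gamma)$ on $B\cap g_{-t}\gamma B$. Let $E'$ be open, with compact closure in $E$. For large $t$, an admissible $\gamma\in\Gamma$ with $u_t(\gamma)>0$ and $\varphi(\gamma)/t\in E'$ belongs to $\mathcal A$. By \eqref{eq:mix} and Lemma~\ref{lem:close}, we may take $a=\P(\sigma Z\in E')$ in \eqref{eq:count}.

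Now sum over the boxes. Each closed geodesic contributes segments of total length at most $R$. Letting $\eps\to0$ and $E'\uparrow E$, we get
\begin{equation}\label{eq:lower}
\liminf_{R\to\infty}\,hR\,e^{-hR}\,\#\{\mbox{closed geodesics}:\ \ell\le R,\ \varphi/\ell\in E\}\ge\P(\sigma Z\in E)\,.
\end{equation}

\smallskip\noindent
{\em The total number of closed geodesics.} Take the closed geodesics of length at most $R$ in $\cQ/\Gamma_0$, and consider their lifts to $\cQ/\Gamma$. By \eqref{eq:pgt}, the lifts have total length at most $(k+o(1))\,e^{hR}/h$. Mixing on the two quotients gives
\[
\sum_{\gamma\in\Gamma_0\setminus\Gamma}u_t(\gamma)\to(k-1)\,\mu(B)^2\,.
\]
Apply \eqref{eq:count} to the admissible elements of $\Gamma_0\setminus\Gamma$, sum over the boxes, and let $\eps\to0$. This shows that the lifts which are longer than their projections have total length at least $(k-1-o(1))\,e^{hR}/h$. The other lifts therefore have total length at most $(1+o(1))\,e^{hR}/h$.

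A closed geodesic of length at most $R$ in $\cQ/\Gamma$ is one of these other lifts, or else its projection has length at most $R/2$. Thus, for $0<\delta<1/2$,
\[
N_\Gamma(R)\le(1+o(1))\,\frac{e^{hR}}{h(1-\delta)R}+k\,N_{\Gamma_0}((1-\delta)R)\,.
\]
Hence $\limsup hR\,e^{-hR}N_\Gamma(R)\le1$. Together with \eqref{eq:lower} and the portmanteau theorem, this proves the theorem.
\end{proof}

\subsection{Pure braids}
Let $n\ge4$. The quotient of the pure braid group $P_n$ by the full twist is the pure mapping class group of the sphere with $n+1$ punctures. A type of curve is described by the set $I\subset\{1,\dots,n\}$ of strands which it encloses, where $2\le|I|\le n-1$.

Write $\lk_{ij}(\beta)$ for the linking number of the strands $i$ and $j$, and ${\rm wr}(\beta)=2\sum_{i<j}\lk_{ij}(\beta)$ for the writhe. The fractional Dehn twist coefficient $\fd$ is a homogeneous quasimorphism; see Malyutin \cite{malyutin}. It equals $1$ on the full twist and $0$ on the twists about the curves above. So $\lk_{ij}-\fd$ descends to the quotient. With the convention $(-1)!!=1$, put
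\[
p_m=\frac{(2m-5)!!\,(2n-2m-3)!!}{(2n-5)!!}\,,\qquad2\le m\le n-1\,.
\]

\begin{theorem}\label{thm:braid}
Let $\beta_R\in P_n$ represent a uniformly chosen closed geodesic of length at most $R$. Then
\[
\Big(\frac{\lk_{ij}(\beta_R)-\fd(\beta_R)}{\ell(\beta_R)}\Big)_{i<j}\std\Big(\frac1\pi\sum_{I\supset\{i,j\}}p_{|I|}\,Z_I\Big)_{i<j}\,,
\]
where the $Z_I$ are independent standard Cauchy variables. Each coordinate of the limit has the law of $Z/\pi$, and
\[
\frac{{\rm wr}(\beta_R)-n(n-1)\,\fd(\beta_R)}{\ell(\beta_R)}\std\frac{n(n-1)}\pi\,Z\,.
\]
\end{theorem}

\begin{remark}
For $n=3$, the function ${\rm wr}-6\,\fd$ is the Rademacher function. The scale $n(n-1)/\pi$ then agrees with the constant $6/\pi$ in Theorem~\ref{thm:sarnak}.
\end{remark}

\begin{remark}
The signature of the closed braid is a quasimorphism. Its homogenization takes the value $-\lfloor m^2/2\rfloor$ on the full twist of $m$ strands; see Gambaudo and Ghys \cite{gg}. Hence $({\rm sign}(\beta_R)+\lfloor n^2/2\rfloor\,\fd(\beta_R))/\ell(\beta_R)$ converges to a Cauchy law with scale $\pi^{-1}\sum_{m=2}^{n-1}\binom nm\,p_m\lfloor m^2/2\rfloor$.
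\end{remark}

\begin{proof}
Up to a common sign, $\lk_{ij}-\fd$ takes the value $1$ on the type $I$ if $\{i,j\}\subset I$, and $0$ otherwise. By Theorem~\ref{thm:closed}, the first assertion amounts to
\begin{equation}\label{eq:aez}
\ca(I)=\frac{p_{|I|}}{2\pi^2}\,.
\end{equation}

We read this off from Athreya, Eskin and Zorich \cite[Section 4]{aez}. The principal stratum has $n+1$ poles and $n-3$ simple zeros. Put $m=|I|$ and $m'=n+1-m$. Almost surely, every cylinder belongs to one of two kinds of labeled configurations.

If $m=2$ or $m'=2$, the cylinder is a ``pocket''. There are $n-3$ choices for the zero on its boundary. Each has the unweighted Siegel--Veech constant $1/(\pi^2(2n-6))$.

Otherwise the cylinder is a ``dumbbell''. There are $\binom{n-3}{m-2}(m-2)(m'-2)$ ways to divide the zeros between the two sides and to choose a zero on each boundary circle. Each has the unweighted constant
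\[
\frac{2\,(2m-5)!\,(2m'-5)!}{\pi^2\,(2n-6)!}\,.
\]

In both cases the sum is $(2m-5)!!\,(2m'-5)!!/(2\pi^2(2n-7)!!)$. By the same reference, weighting by area divides each constant by $2n-5$. This proves \eqref{eq:aez}.

The exponential generating functions of $((2a-1)!!)_{a\ge0}$ and $((2a-3)!!)_{a\ge1}$ are $(1-2x)^{-1/2}$ and $1-(1-2x)^{1/2}$. Their product is $(1-2x)^{-1/2}-1$. Comparing the coefficients of $x^{n-2}$, we obtain
\[
\sum_{I\supset\{i,j\}}p_{|I|}=\sum_{m=2}^{n-1}\binom{n-2}{m-2}\,p_m=1\,.
\]
The scales of independent Cauchy variables add. So each coordinate has scale $1/\pi$. All coefficients are non-negative, so twice the sum of the coordinates has scale $n(n-1)/\pi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{aw} M. Aizenman and S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems. {\em Probab. Theory Related Fields} {\bf 163} (2015), 61--87.
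\bibitem{ahf} F. Arana-Herrera and G. Forni, From limit theorems to mixing limit theorems. arXiv:2405.16825.
\bibitem{ahh} F. Arana-Herrera and P. Honaryar, Closed geodesics on surfaces: topology, geometry, arithmetic. Preprint.
\bibitem{abem} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, Lattice point asymptotics and volume growth on Teichm\"uller space. {\em Duke Math. J.} {\bf 161} (2012), 1055--1111.
\bibitem{aez} J. Athreya, A. Eskin and A. Zorich, Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb C{\rm P}^1$. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016), 1311--1386.
\bibitem{bh} M. Bj\"orklund and T. Hartnick, Biharmonic functions on groups and limit theorems for quasimorphisms along random walks. {\em Geom. Topol.} {\bf 15} (2011), 123--143.
\bibitem{bve} C. Burrin and F. von Essen, Windings of prime geodesics. arXiv:2209.06233.
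\bibitem{scl} D. Calegari, {\em scl.} MSJ Memoirs 20, Mathematical Society of Japan, 2009.
\bibitem{cf} D. Calegari and K. Fujiwara, Combable functions, quasimorphisms, and the central limit theorem. {\em Ergodic Theory Dynam. Systems} {\bf 30} (2010), 1343--1369.
\bibitem{crh} P.D. Carrasco and F. Rodriguez Hertz, Thermodynamic formalism for quasimorphisms: bounded cohomology and statistics. arXiv:2504.06054.
\bibitem{ek} H. Endo and D. Kotschick, Bounded cohomology and non-uniform perfection of mapping class groups. {\em Invent. Math.} {\bf 144} (2001), 169--175.
\bibitem{elj} N. Enriquez and Y. Le Jan, Statistic of the winding of geodesics on a Riemann surface with finite area and constant negative curvature. {\em Rev. Mat. Iberoam.} {\bf 13} (1997), 377--401.
\bibitem{emas} A. Eskin and H. Masur, Asymptotic formulas on flat surfaces. {\em Ergodic Theory Dynam. Systems} {\bf 21} (2001), 443--478.
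\bibitem{em} A. Eskin and M. Mirzakhani, Counting closed geodesics in moduli space. {\em J. Mod. Dyn.} {\bf 5} (2011), 71--105.
\bibitem{emm} A. Eskin, M. Mirzakhani and A. Mohammadi, Isolation, equidistribution, and orbit closures for the ${\rm SL}(2,\R)$ action on moduli space. {\em Ann. of Math.} {\bf 182} (2015), 673--721.
\bibitem{emr} A. Eskin, M. Mirzakhani and K. Rafi, Counting closed geodesics in strata. {\em Invent. Math.} {\bf 215} (2019), 535--607.
\bibitem{gadre1} V. Gadre, Partial sums of excursions along random geodesics and volume asymptotics for thin parts of moduli spaces of quadratic differentials. {\em J. Eur. Math. Soc.} {\bf 19} (2017), 3053--3089.
\bibitem{gadre2} V. Gadre, Trimmed sums of twists and the area Siegel--Veech constant. arXiv:1909.02086.
\bibitem{gmt} V. Gadre, J. Maher and G. Tiozzo, Word length statistics for Teichm\"uller geodesics and singularity of harmonic measure. {\em Comment. Math. Helv.} {\bf 92} (2017), 1--36.
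\bibitem{gg} J.-M. Gambaudo and \'E. Ghys, Commutators and diffeomorphisms of surfaces. {\em Ergodic Theory Dynam. Systems} {\bf 24} (2004), 1591--1617.
\bibitem{gm} F. Gardiner and H. Masur, Extremal length geometry of Teichm\"uller space. {\em Complex Variables Theory Appl.} {\bf 16} (1991), 209--237.
\bibitem{ghys} \'E. Ghys, Knots and dynamics. In {\em International Congress of Mathematicians (Madrid, 2006)}, Vol. I, 247--277.
\bibitem{glj} Y. Guivarc'h and Y. Le Jan, Asymptotic winding of the geodesic flow on modular surfaces and continuous fractions. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 26} (1993), 23--50.
\bibitem{malyutin} A.V. Malyutin, Twist number of (closed) braids. {\em St. Petersburg Math. J.} {\bf 16} (2005), 791--813.
\bibitem{margulis} G.A. Margulis, {\em On Some Aspects of the Theory of Anosov Systems.} Springer, Berlin, 2004.
\bibitem{masur} H. Masur, Interval exchange transformations and measured foliations. {\em Ann. of Math.} {\bf 115} (1982), 169--200.
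\bibitem{mm} H. Masur and Y. Minsky, Geometry of the complex of curves II: hierarchical structure. {\em Geom. Funct. Anal.} {\bf 10} (2000), 902--974.
\bibitem{ms} H. Masur and J. Smillie, Hausdorff dimension of sets of nonergodic measured foliations. {\em Ann. of Math.} {\bf 134} (1991), 455--543.
\bibitem{minsky92} Y. Minsky, Harmonic maps, length, and energy in Teichm\"uller space. {\em J. Differential Geom.} {\bf 35} (1992), 151--217.
\bibitem{minsky96} Y. Minsky, Extremal length estimates and product regions in Teichm\"uller space. {\em Duke Math. J.} {\bf 83} (1996), 249--286.
\bibitem{mozzochi} C.J. Mozzochi, Linking numbers of modular geodesics. {\em Israel J. Math.} {\bf 195} (2013), 71--95.
\bibitem{rafi} K. Rafi, A combinatorial model for the Teichm\"uller metric. {\em Geom. Funct. Anal.} {\bf 17} (2007), 936--959.
\bibitem{rees} M. Rees, An alternative approach to the ergodic theory of measured foliations on surfaces. {\em Ergodic Theory Dynam. Systems} {\bf 1} (1981), 461--488.
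\bibitem{sarnak} P. Sarnak, Linking numbers of modular knots. {\em Commun. Math. Anal.} {\bf 8} (2010), 136--144.
\bibitem{vardi} I. Vardi, Dedekind sums have a limiting distribution. {\em Internat. Math. Res. Notices} (1993), 1--12.
\bibitem{veech} W.A. Veech, The Teichm\"uller geodesic flow. {\em Ann. of Math.} {\bf 124} (1986), 441--530.
\end{thebibliography}
\end{document}
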